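\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}

\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newcommand{\para}{\medskip\refstepcounter{subsection}\noindent\textbf{\thesubsection.}\ }
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Ind}{Ind}
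\DeclareMathOperator{\Art}{Art}
\DeclareMathOperator{\loc}{loc}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bT}{\mathbf T}
\newcommand{\bD}{\mathbf D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\oD}{\overline D}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\eps}{\varepsilon}

\title[Adjoint Selmer classes in positive defect]{Integral adjoint Selmer classes and tangent spaces of Hecke algebras in positive defect}
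\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the adjoint Bloch--Kato Selmer group, with divisible coefficients, of a cuspidal, regular algebraic automorphic representation of $\GL_n$ over a CM field. No self-duality and no residual hypothesis is assumed. We show that this group embeds in the tangent space of the Hecke algebra, up to an error depending only on the image of the Galois representation, and we bound its order by an invariant of the cohomology complex. If a soluble base change and an automorphic induction are allowed, the only hypothesis is irreducibility over the cyclotomic tower. This gives an integral form of a vanishing theorem of A'Campo, Hevesi, Thorne and Whitmore, under weaker hypotheses.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a CM number field, let $\pi$ be a cuspidal, regular algebraic automorphic representation of $\GL_n(\bbA_F)$, and let $\iota:\overline\bbQ_p\to\bbC$ be an isomorphism. Choose a model $\rho:G_F\to\GL_n(\cO)$ of $r_{\pi,\iota}$ over the integers of a large enough finite extension $E/\bbQ_p$. Bloch and Kato \cite{BK90} attach to the adjoint representation the group
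\[
\Sel(\rho)=\ker\Big(H^1(F,\ad\rho\otimes E/\cO)\to\prod_v\frac{H^1(F_v,\ad\rho\otimes E/\cO)}{\operatorname{im}H^1_f(F_v,\ad\rho\otimes E)}\Big).
\]
Their conjectures predict that it is finite, which is to say that $H^1_f(F,\ad r_{\pi,\iota})=0$. They also relate its size to the adjoint $L$-value of $\pi$, which is in turn related to congruences in cohomology (see \cite{BR17}).

A'Campo, Hevesi, Thorne and Whitmore \cite{AHTWa} prove finiteness when $\rho(G_{F(\zeta_{p^\infty})})$ is enormous and $\rho$ is pure at every finite place. In this paper we weaken both hypotheses and strengthen the conclusion: we show that the classes in $\Sel(\rho)$ are themselves automorphic.

Let $C$ be the cochain complex of the locally symmetric space in whose cohomology $\pi$ occurs, and let $q_1$ be the top degree in which it occurs (see \S\ref{setup}). Let $\bbT$ be the quotient of the unramified Hecke algebra $\bbT^S$ acting faithfully on $\bigoplus_mH^{q_1}(C/\varpi^m)$, and let $\fq_\bbT\le\bbT$ be the prime ideal of $\pi$. Finally, let $\eta\le\cO$ be the ideal generated by the composites
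\[ \cO[-q_1]\to C\to\cO[-q_1] \]
in the derived category of $\bbT^S$-modules, where $\bbT^S$ acts on $\cO$ by the eigenvalues of $\pi$. This ideal is non-zero. In fact it contains the product of the congruence ideals $\eta_i$ of the individual groups $H^i(C)$ (Definition \ref{def_eta} and Lemma \ref{lem_eta}).

\begin{thmA}
Suppose that the following conditions hold:
\begin{enumerate}
\item $r_{\pi,\iota}|_{G_{F(\zeta_{p^\infty})}}$ is irreducible.
\item $\rho|_{G_{F_v}}$ is generic for every finite place $v$.
\item $(F,\pi,p)$ is prepared, in the sense of Definition \ref{def_prepared}. (This can always be arranged by soluble base change.)
\end{enumerate}
Then there is an explicit integer $\kappa\ge0$, depending only on $E$ and on the image of $\rho\times\cyc$, with the following properties:
\begin{enumerate}
\item[(a)] There is a homomorphism $\Sel(\rho)\to\Hom_\cO(\fq_\bbT/\fq_\bbT^2,E/\cO)$ whose kernel is killed by $\varpi^\kappa$.
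\item[(b)] $\length_\cO\varpi^\kappa\Sel(\rho)\le\length_\cO\cO/\eta\le\sum_i\length_\cO\cO/\eta_i<\infty$.
\end{enumerate}
\end{thmA}

The map in (a) is a multiple of the obvious one, which sends a first-order deformation of $\rho$ to its characteristic polynomials. There are no local error terms, and $\kappa$ does not otherwise depend on the weight, the level or the field. Condition (2) follows from purity. The next theorem dispenses with conditions (2) and (3), at the cost of replacing $\pi$ by a functorial transfer.

\begin{thmB}
Let $F$ be a CM or totally real field, and suppose only that $r_{\pi,\iota}|_{G_{F(\zeta_{p^\infty})}}$ is irreducible. Then, after enlarging $E$, there are CM fields $F_2'/F_2/F$ and a character $\chi:G_{F_2'}\to\cO^\times$ such that $\rho'=\Ind_{F_2'}^{F_2}(\rho\otimes\chi)$ is attached to a cuspidal, regular algebraic automorphic representation and satisfies conclusions (a) and (b) of Theorem A. There is a homomorphism $\Sel(\rho)\to\Sel(\rho')$ whose kernel is killed by $[F_2':F]$. In particular, $H^1_f(F,\ad r_{\pi,\iota})=0$.
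\end{thmB}

The last assertion contains the main theorem of \cite{AHTWa}, as well as the more general \cite[Theorem 5.1]{AHTWa}. Under the customary residual hypotheses the error in Theorem A disappears.

\begin{introcor}
In the situation of Theorem A, suppose that $p\ge2(n+1)$, that $\overline\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and that $\zeta_p$ does not lie in the field cut out by $\ad\overline\rho$. Then $\Sel(\rho)$ embeds in $\Hom_\cO(\fq_\bbT/\fq_\bbT^2,E/\cO)$, and $\#\Sel(\rho)\le\#\cO/\eta$.
\end{introcor}

(Here the weight is arbitrary, and neither ordinarity nor a Fontaine--Laffaille condition is imposed.)

Earlier work falls into two groups. The first concerns vanishing in characteristic $0$. For the conjugate self-dual part of the Selmer group of a polarizable representation, this was proved in increasing generality in \cite{Kis04,All16,NT23,Tho22}; the last of these assumes only condition (1). In positive defect there are \cite{AC24} and \cite{AHTWa}. The second group concerns divisible coefficients, and begins with Wiles \cite{Wil95}. Such results are usually deduced from integral $R=\bbT$ theorems. Khare and Patrikis \cite{KP26} have recently obtained explicit bounds without one, for Hilbert modular forms satisfying the Taylor--Wiles hypothesis. Theorem A is a result of the second kind in positive defect. Here torsion classes are present, and the available Galois determinants are defined only modulo a nilpotent ideal, which could a priori account for the whole tangent space of $\bbT$.

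We now sketch the proof. As in \cite{AHTWa}, we combine the patching of complexes \cite{CG18} with Pan's use of ultrafilters \cite{Pan22}, and we rely on the local-global compatibility theorems of \cite{Hev26,AHTWb}. Multiplicity one makes the patched cohomology in degree $q_1$ a cyclic module over the diamond algebra. Tangent vectors to its \emph{reduced} support give Galois cocycles, and a count of dimensions shows that every Bloch--Kato cocycle with the permitted ramification arises in this way. (The use of multiplicity one to produce ramified classes goes back to \cite{Wil95}; see also \cite{Kis04,KP26}.)

A fixed multiple of any class in $\Sel(\rho)$ lifts to such a cocycle, ramified at a bounded number of Taylor--Wiles places. Many more places are needed to prove that this cocycle is automorphic, but they can be discarded before any question of integrality is asked. This is why $\kappa$ is uniform. Lemmas \ref{lem_koszul} and \ref{lem_lift} then control the denominators of the first-order variation of the Hecke eigenvalues. The first of these lemmas, and the definition of $\eta$, are modelled on the congruence ideals in higher codimension of Iyengar, Khare and Manning \cite{IKM24,IKM25}.

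Two further points need attention. To allow images that are not enormous we use the parahoric level structures of \cite{Tho22}. Local-global compatibility is known only up to semisimplification, so we must exclude monodromy at these places. We do so by choosing them in two rounds, in such a way that Frobenius becomes regular along the patched family. To allow non-generic places we tensor with an induced character, a device familiar from work of Harris \cite{Har09}, and use the resulting symmetry of the local deformation space (Lemma \ref{lem_local}).

We have not been able to remove hypothesis (1), and we prove no lower bound for $\Sel(\rho)$. At a reducible point, the places used here do not detect the off-diagonal part of the dual Selmer group.

\subsection*{Notation}

We follow the conventions of \cite{AHTWa} for Galois groups, class field theory and $r_{\pi,\iota}$. We write $\varpi$ for a uniformizer of $\cO$, $\ord$ for the valuation with $\ord\varpi=1$, $\cyc$ for the $p$-adic cyclotomic character, and $E[\eps]$ for the dual numbers. We assume that $E$ contains the images of all embeddings of $F$ and the eigenvalues of all elements of $\rho(G_F)$.

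A local representation is \emph{generic} if its Weil--Deligne representation admits no non-zero map to its twist by $\cyc$. We use freely that $r_{\pi,\iota}$ is de Rham with distinct Hodge--Tate weights, and satisfies local-global compatibility up to semisimplification at all finite places \cite{Var24,AHTWb}.

The Hecke algebra $\bbT^S$ is the polynomial ring over $\cO$ on the coefficients of the Hecke polynomials $P_w(X)$, $w\notin S$, with the constant terms inverted. We define $\lambda:\bbT^S\to\cO$ by $\lambda(P_w(X))=\det(X-\rho(\Frob_w))$, and set $\fq=\ker\lambda$. We fix a non-principal ultrafilter $\cF$ on the positive integers, and write $\prod_\cF$ for the ultraproduct over the index $N$.

\section{Preliminaries in commutative algebra}

\begin{lemma}\label{lem_koszul}
Let $P=\cO[z_1,\dots,z_j,X_1,\dots,X_k]$, acting on $\cO$ and $E$ with all variables acting as $0$. Let $(a_{il})$ be a $j\times k$ matrix over $E$, and let $B_i$ denote $E[\eps]$ with $z_{i'}$ acting as $\delta_{ii'}\eps$ and $X_l$ as $a_{il}\eps$. Suppose given:
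\begin{enumerate}
\item a complex $D$ of $P$-modules, on each term of which $z_1,\dots,z_j$ is a regular sequence;
\item morphisms $f:\cO\to\oD$ and $g:\oD\to\cO$ in $\bD(P/(z))$, where $\oD=D/(z)$, such that $D\to\oD\to\cO\to E$ lifts in $\bD(P)$ to each $B_i$.
\end{enumerate}
Then the product of $gf\in\cO$ with any minor of $(a_{il})$ lies in $\cO$.
\end{lemma}

\begin{proof}
Write $H_*(z,X;-)$ and $H_*(X;-)$ for Koszul homology. By (1), the composite $H_k(z,X;D)\to H_k(z,X;\oD)\to H_k(X;\oD)$ is an isomorphism. The image under $f$ of the generator $dX_1\wedge\dots\wedge dX_k$ of $H_k(X;\cO)$ therefore comes from a class in $H_k(z,X;D)$. Let $\xi$ be the image of this class under $g$. It lies in
\[ H_k(z,X;\cO)=\textstyle\bigwedge^k\big(\bigoplus_i\cO\,dz_i\oplus\bigoplus_l\cO\,dX_l\big), \]
and its coefficient of $dX_1\wedge\dots\wedge dX_k$ is $gf$.

The connecting homomorphism for $0\to E\eps\to B_i\to E\to0$ is contraction with the linear form $dz_{i'}\mapsto\delta_{ii'}$, $dX_l\mapsto a_{il}$. By (2), it kills $\xi$. So $\xi$ lies in the top exterior power of the common kernel of these $j$ forms, that is,
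\[ \xi=gf\cdot\textstyle\bigwedge_{l=1}^k\big(dX_l-\sum_ia_{il}\,dz_i\big). \]
The coefficients of $\xi$ lie in $\cO$, and they are, up to sign, the products in the statement.
\end{proof}

\begin{lemma}\label{lem_lift}
Let $D$ be a complex of $\cO\llbracket z\rrbracket$-modules with terms $\oD^i\llbracket z\rrbracket$, where each $\oD^i$ is $\cO$-torsion-free. Let $f\in\oD^0$, and let $g:\oD^0\to\cO$ be a linear form with $y=g(f)\ne0$. Suppose that $D$ has an endomorphism $\theta$ whose reduction modulo $z$ is homotopic to a map which is $g(\cdot)f$ in degree $0$ and zero in degree $1$. Let $D'$ be the complex with terms $\oD^i\llbracket z'\rrbracket$ obtained by substituting $z=y^2z'$. Then $f$ is the constant term of a cocycle in $D'$.
\end{lemma}

\begin{proof}
Extend $g$ and the homotopy coefficientwise. After modifying $\theta$ by the homotopy, we have $\theta=g(\cdot)f+zu$ in degree $0$ and $\theta=zu'$ in degree $1$, for some linear maps $u,u'$. The equation
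\[ \mu=1+\sum_{i\ge1}y^{i-1}(z'/\mu)^i\,g(u^if) \]
can be solved recursively for $\mu\in1+z'\cO\llbracket z'\rrbracket$. Put $\tilde f=\sum_{i\ge0}(yz'u/\mu)^if$. Then $g(\tilde f)=y\mu$ and $(y\mu-zu)\tilde f=y\mu f$, so $\theta\tilde f=y\mu\tilde f$. Applying the differential gives $y(\mu-yz'u')\,d\tilde f=0$. Since $\mu-yz'u'$ is invertible, $d\tilde f=0$.
\end{proof}

\begin{definition}\label{def_eta}
Let $C$ be a complex of $\bbT^S$-modules such that $H^*(C)$ is finite over $\cO$ and $H^*(C)_\fq\neq 0$. Let $q_1$ be the largest degree with $H^{q_1}(C)_\fq\ne0$. We write $\eta\le\cO$ for the ideal generated by the composites $\cO[-q_1]\to C\to\cO[-q_1]$ in $\bD(\bbT^S)$. We write $\eta_i\le\cO$ for the ideal generated by the elements $\lambda(\theta)$, where $\theta\in\bbT^S$ is such that $\theta H^i(C)$ is $\cO$-torsion-free and killed by $\fq$.
\end{definition}

\begin{lemma}\label{lem_eta}
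Suppose that $(C\otimes_{\cO,\iota}\bbC)_\fq$ is isomorphic in $\bD(\bbT^S)$ to a complex that is killed by $\fq$ and has zero differentials. Then $0\ne\prod_i\eta_i\subset\eta$.
\end{lemma}

\begin{proof}
Write $H^i=H^i(C)$. Some element of $\bbT^S$ acts on $H^*\otimes E$ as a non-zero multiple of the projector onto $H^*_\fq$. Multiplying it by a large power of $\varpi$ shows that $\eta_i\ne0$. Choose $\theta_i$ as in the definition, with $\lambda(\theta_i)$ generating $\eta_i$, and with $\theta_i=1$ if $H^i=0$. Let $C'=\tau_{\le q_1}C$.

For $i>q_1$ we have $\theta_iH^i=0$. So $\prod_{i>q_1}\theta_i$ is zero on $\tau_{>q_1}C$, and its action on $C$ factors through a morphism $C\to C'$. Choose a surjection $\theta_{q_1}H^{q_1}\to\cO$, and let $g_0:H^{q_1}\to\cO$ be its composite with $\theta_{q_1}$. We obtain $g:C\to C'\to\cO[-q_1]$. Choose $h\in H^{q_1}$ with $g_0(h)=1$. Then $\theta_{q_1}h$ defines a morphism $f_{q_1}:\cO[-q_1]\to\tau_{\ge q_1}C'$, and $g_0(\theta_{q_1}h)=\lambda(\theta_{q_1})$.

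It remains to show that, for any $f_{i+1}:\cO[-q_1]\to\tau_{\ge i+1}C'$, the morphism $\lambda(\theta_i)f_{i+1}$ lifts to $\tau_{\ge i}C'$. The obstruction to lifting $f_{i+1}$ is a class $o\in\Ext^{q_1-i+1}_{\bbT^S}(\cO,H^i)$, and it suffices that $o$ should die under $\theta_i:H^i\to\theta_iH^i$. By hypothesis, $o$ dies under $H^i\to(H^i\otimes\bbC)_\fq$, hence under $H^i\to\theta_iH^i\otimes\bbC$. If $Y$ is killed by $\fq$, the Koszul resolution gives $\Ext^*_{\bbT^S}(\cO,Y)=\Hom_\cO(\bigwedge^*\fq/\fq^2,Y)$. So the inclusion $\theta_iH^i\subset\theta_iH^i\otimes\bbC$ is injective on $\Ext$ groups, and we are done.
\end{proof}

\para\label{para_Z}
The next lemma is needed only for Theorem B. Fix an integer $q>1$, and let $\cZ_n$ be the scheme over $\overline\bbQ_p$ of pairs $(\Phi,N)\in\GL_n\times M_n$ with $N\Phi=q\Phi N$. It is equidimensional of dimension $n^2$ \cite[\S2]{Hel23}.

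For a point $x=(\Phi,N)$, let $Z^1(x)$ be the Zariski tangent space, $B^1(x)$ the tangent space of the conjugacy class, and $h^0(x)=n^2-\dim B^1(x)$. Put
\[ Z^1_f(x)=B^1(x)+\{(Y,0):NY=qYN\}. \]
This is the space of $(\dot\Phi,\dot N)\in Z^1(x)$ with $\dot N\in[M_n,N]$. The matrices $Y$ that occur form the space $\Phi\cdot\mathfrak z(N)$, where $\mathfrak z(N)$ is the centralizer of $N$. Hence $\dim Z^1_f(x)=n^2$.

\begin{lemma}\label{lem_local}
Let $x_0\in\cZ_{n_0}$, let $m>n_0$, and let $x=x_0^{\oplus m}$, so that $Z^1(x)=Z^1(x_0)\otimes M_m$. Let $\cC$ be a reduced irreducible component of the formal completion of $\cZ_{mn_0}$ at $x$. Then the tangent space of $\cC$ has the form
\[ T\cC=U_0\otimes1\ \oplus\ U_1\otimes\mathfrak{sl}_m, \]
with $\dim U_1\ge n_0^2$. If $\dim U_1=n_0^2$, then $T\cC\supset Z^1_f(x)$.
\end{lemma}

\begin{proof}
The connected group $\GL_m$ fixes $x$, so it preserves $\cC$. This gives the form of $T\cC$. We have $\dim U_0\le2n_0^2$ and $\dim U_0+(m^2-1)\dim U_1\ge m^2n_0^2$. Since $m^2-1>n_0^2$, it follows that $\dim U_1\ge n_0^2$.

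Suppose that equality holds. Choose a minimal set of generators of the maximal ideal of $\cC$ consisting of weight vectors for the diagonal torus of $\GL_m$. Exactly $(m^2-m)n_0^2$ of them have non-zero weight. Their vanishing locus has dimension at least $mn_0^2$. It is fixed by the torus, so it lies in the block diagonal locus $(\cZ_{n_0})^m$. It therefore contains a product $\cC_1\times\dots\times\cC_m$ of formal components of $\cZ_{n_0}$ at $x_0$. Then $T\cC_1\otimes E_{11}\subset T\cC$, so $T\cC_1\subset U_0\cap U_1$. Comparing dimensions gives $U_1=T\cC_1\subset U_0$.

It remains to show that $Z^1_f(x_0)\subset U_1$. Formal components are stable under formal conjugation, so $B^1(x_0)\subset U_1$. Write $x_0=(\Phi,N)$, and let $Y\in\Phi\cdot\mathfrak z(N)$. Consider the family over $\overline\bbQ_p\llbracket t,w\rrbracket$ given by
\[ x(t,w)=\left(\begin{pmatrix}(1+t)\Phi&wY\\0&\Phi\end{pmatrix}\oplus\Phi^{\oplus(m-2)},\ N^{\oplus m}\right). \]
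The family $x(t,0)$ lies in $\cC$, because $\cC_1$ is stable under formal scaling of $\Phi$. The map $Z\mapsto Z\Phi-(1+t)\Phi Z$ from $\mathfrak z(N)$ to $\Phi\cdot\mathfrak z(N)$ is invertible over $\overline\bbQ_p(t)$, because its coefficient of $t$ is invertible. So it sends some $Z\in\mathfrak z(N)\llbracket t\rrbracket$ to $t^kY$, for some $k\geq 0$. Conjugating $x(t,0)$ by $1+w'Z\otimes E_{12}$, we see that $x(t,t^kw')$ lies in $\cC$. The substitution $w=t^kw'$ is injective on power series, so $x(t,w)$ lies in $\cC$. Thus $(Y,0)\in U_1$.
\end{proof}

\section{Selmer groups and Taylor--Wiles systems}

In this section $F$ is a CM field, $S$ is a finite set of finite places containing those above $p$, and $\rho:G_{F,S}\to\GL_n(\cO)$ is de Rham with distinct Hodge--Tate weights. We assume that $\rho\otimes E$ is absolutely irreducible on $G_{F(\zeta_{p^\infty})}$. We put $T=\ad\rho$, $V=T\otimes E$ and $W=V/T$. We identify $T$ with its dual by the trace, and fix a generator of $\bbZ_p(1)$.

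\begin{definition}\label{def_marked}
A \emph{marked element} is an element $\sigma\in G_{F,S}$ with $\cyc(\sigma)=1$, together with a factorization $\det(X-\rho(\sigma))=P^+P^-$ into monic polynomials over $\cO$, such that $\deg P^+\ge1$ and the resultant $\delta$ of $P^+$ and $P^-$ is non-zero. We write $e\in V$ for the projector onto $\ker P^+(\rho(\sigma))$ along $\ker P^-(\rho(\sigma))$, and put $u=\delta e\in\cO[\rho(\sigma)]$.

Let $a$ be the least value of $\ord(\cyc(\sigma)-1)$, over those $\sigma\in G_{F,S}$ for which $\rho(\sigma)$ is scalar. Let $b\geq 0$ be the least integer such that $\varpi^bT$ lies in the span of the matrices $u$ of the marked elements with $\ord\delta\le b$. We set
\[ r_0=n^2([E:\bbQ_p]+1),\qquad\kappa=a+(r_0+4)b. \]
\end{definition}

\begin{lemma}\label{lem_image}
The numbers $a$ and $b$ are finite. Moreover, $H=\rho(G_{F(\zeta_{p^\infty})})$ contains an element with $n$ distinct eigenvalues.
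\end{lemma}

\begin{proof}
Let $G$ be the image of $\rho\times\cyc$, a $p$-adic Lie group. It has a faithful semisimple representation, so $\operatorname{Lie}G$ is a semisimple $G$-module. The surjection $d\cyc:\operatorname{Lie}G\to\bbQ_p$ is therefore split by an invariant element, whose component in $M_n(E)$ is scalar by Schur's lemma. Exponentiating a multiple of it shows that $a$ is finite.

It also follows that $\operatorname{Lie}H$ and $\operatorname{Lie}\rho(G_F)$ agree modulo scalars. By \cite{Sen73}, the $\bbC_p$-span of the latter contains the Sen operator, which has distinct eigenvalues. So the discriminant does not vanish on $\operatorname{Lie}H$, and exponentiating gives the last assertion.

The Zariski closure $\mathbf H$ of $H$ is reductive. Each of its components contains a semisimple element $g$. If $Z$ is the connected centralizer of $g$, the conjugation map $\mathbf H^\circ\times gZ\to g\mathbf H^\circ$ is smooth at $(1,g)$, and $gz$ is semisimple for generic $z\in Z$. So the semisimple elements contain a dense open subset of $\mathbf H$. By Burnside's theorem, the semisimple elements of $H$ span $M_n(E)$. Their spectral projectors do too, so $b$ is finite. (Compare \cite[\S4]{Tho22}.)
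\end{proof}

An element of $G$ realizing $a$ is central. Hence $H^0(F,V(1))=0$, and $\varpi^a$ kills $H^1(G,W(1))$.

A class $c\in H^1(G_{F,S},W)$ defines a derivation $d_c:\bbT^S\to E/\cO$ over $\lambda$, by the rule that $\lambda+\eps d_c$ sends $P_w(X)$ to the characteristic polynomial of $\Frob_w$ on $(1+\eps c)\rho$. The following is an explicit form of part of \cite[Proposition 2.7]{NT23}.

\begin{lemma}\label{lem_trace}
If $d_c=0$, then $\varpi^{3b}c=0$.
\end{lemma}

\begin{proof}
The map $\gamma\mapsto c(\gamma)\rho(\gamma)$ extends to a derivation $\nabla:\cO[G_{F,S}]\to W$, and $\tr\nabla=0$ by the Chebotarev density theorem. The algebra $R=\rho(\cO[G_{F,S}])$ contains $\varpi^bT$. If $\rho(y)=0$, then $\tr(\nabla(y)R)=0$, so $\varpi^b\nabla(y)=0$. Thus $\varpi^b\nabla$ descends to a derivation $\nabla':R\to W$.

The element $\sum_i\varpi^bE_{i1}\otimes\varpi^bE_{1i}$ of the bimodule $R\otimes_\cO R$ commutes with $R$. Applying $y_1\otimes y_2\mapsto\nabla'(y_1)y_2$ to this relation gives $\varpi^{2b}\nabla'(y)=wy-yw$, where $w=\sum_i\nabla'(\varpi^bE_{i1})\varpi^bE_{1i}$. So $\varpi^{3b}c$ is a coboundary.
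\end{proof}

Let $\mathcal X=\Hom_\cO(H^1(G_{F,S},W(1)),E/\cO)$, a finite $\cO$-module. A marked element $\sigma$ defines an element $\loc_\sigma\in\mathcal X$ by $\loc_\sigma(\psi)=\tr(u\,\psi(\sigma))$.

\begin{lemma}\label{lem_realize}
Every element of $\varpi^{a+b}\mathcal X$ is an $\cO$-linear combination of the $\loc_\sigma$ for at most $r_0$ marked elements, each with $\ord\delta\le b$.
\end{lemma}

\begin{proof}
For $t\in T$ and $\nu\in\ker(\rho\times\cyc)$, let $[t,\nu]\in\mathcal X$ be the functional $\psi\mapsto\tr(t\,\psi(\nu))$. It is linear in $t$ and a continuous homomorphism in $\nu$. The common kernel of these functionals is $H^1(G,W(1))$, so their span contains $\varpi^a\mathcal X$.

By Nakayama's lemma there are $n^2$ marked elements $\sigma_k$ with $\ord\delta_k\le b$ such that the span of the $u_k$ contains $\varpi^bT$. For fixed $k$, the elements $[u_k,\nu]$ form a $\bbZ_p$-module. So if $(o_l)$ is a $\bbZ_p$-basis of $\cO$, every element of $\varpi^{a+b}\mathcal X$ has the form $\sum_{k,l}o_l[u_k,\nu_{kl}]$. Finally, $[u_k,\nu]=\loc_{\nu\sigma_k}-\loc_{\sigma_k}$, where $\nu\sigma_k$ has the same marking as $\sigma_k$.
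\end{proof}

\begin{lemma}\label{lem_coset}
Let $\Omega$ be an algebraically closed field of characteristic $0$, and let $\mathcal G\le\GL_n(\Omega)$ be an irreducible subgroup. Let $\mathcal N$ be a normal subgroup containing a conjugate of $\operatorname{diag}(y,1,\dots,1)$, where $y$ is not a root of unity. Then every coset of $\mathcal N$ in $\mathcal G$ contains an element with distinct eigenvalues.
\end{lemma}

\begin{proof}
We may replace both groups by their Zariski closures. Then $\mathfrak n=\operatorname{Lie}\mathcal N$ contains a rank one idempotent $e=w\otimes w^*$. By Clifford theory, $\Omega^n$ is a semisimple $\mathfrak n$-module whose isotypic components are permuted transitively by $\mathcal G$. The one on which $e$ is non-zero is simple. So they are all simple; call them $V_1,\dots,V_h$, with $w\in V_1$.

The $(-1)$- and $1$-eigenspaces of $\ad e$ on $\mathfrak n$ have the form $U\otimes w^*$ and $w\otimes U'$. The subspace $\Omega w+U$ is stable under all three eigenspaces, and is generated by $w$, so it equals $V_1$. Similarly $\Omega w^*+U'=V_1^*$. Taking brackets gives $\mathfrak n\supset\mathfrak{gl}(V_1)$, and hence $\mathcal N\supset\prod_i\GL(V_i)$. In a basis adapted to the $V_i$, each coset therefore contains all the monomial matrices with some given underlying permutation. A general such matrix has distinct eigenvalues.
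\end{proof}

\begin{definition}\label{def_TW}
A \emph{Taylor--Wiles system} $Q$ consists of marked elements $\sigma_1,\dots,\sigma_r$ and, for each $N\ge1$, a set $Q_N=\{v_{1,N},\dots,v_{r,N}\}$ of places outside $S$, with chosen decomposition groups, such that $\Frob_{v_{k,N}}\to\sigma_k$ in $G_{F,S}$ as $N\to\infty$. We require the places of $Q_N$ to have degree one and distinct residue characteristics, unramified in $F$. We say that $Q$ is \emph{full} if the $\loc_{\sigma_k}$ span $\mathcal X\otimes E$.
\end{definition}

We write $\delta_k,e_k,u_k$ for the data attached to $\sigma_k$, and put $\delta_Q=\prod_k\delta_k$. Note that the norm of $v_{k,N}$ tends $p$-adically to $1$.

Let $\Gamma_N$ be the Galois group over $F$ of the maximal pro-$p$ extension, unramified outside $S\cup Q_N$, of the field cut out by $\overline\rho$. Let $\Gamma_N^+\leq\Gamma_N$ be the kernel of $\overline\rho$, and put $\Gamma_Q=\prod_\cF\Gamma_N$. We extend $\rho$ to the abstract group $\Gamma_Q$ by $\rho((\gamma_N))=\lim_\cF\rho(\gamma_N)$. There is a diagonal map $G_F\to\Gamma_Q$. Frobenius lifts at the places $v_{k,N}$ define an element $\phi_k\in\Gamma_Q$. Elements of inertia mapping to the fixed generator of $\bbZ_p(1)$ define an element $\tau_k\in\Gamma_Q$.

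\begin{lemma}\label{lem_internal}
If $Y$ is a finite subquotient of $V$, then
\[ Z^1(\Gamma_Q,Y)=\textstyle\prod_\cF Z^1(G_{F,S\cup Q_N},Y), \]
and this group is finite.
\end{lemma}

\begin{proof}
The cocycles on the right factor through $\Gamma_N$. Since $|Q_N|$ is constant, the pro-$p$ groups $\Gamma_N^+$ have a bounded number of generators. In a pro-$p$ group with generators $g_1,\dots,g_d$, every element of the Frattini subgroup has the form $y^p[y_1,g_1]\cdots[y_d,g_d]$ (see the proof of \cite[Proposition 1.19]{DDMS}).

A cocycle defines a homomorphism $\Gamma_Q\to Y\rtimes\operatorname{Aut}Y$ which carries $\prod_\cF\Gamma_N^+$ into a finite $p$-group. Applying the previous remark repeatedly, we see that it kills $\prod_\cF\Phi^i(\Gamma_N^+)$ for some $i$, where $\Phi^i$ is the iterated Frattini subgroup. The groups $\Gamma_N/\Phi^i(\Gamma_N^+)$ have bounded order, and the lemma follows.
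\end{proof}

\para
For $v\in S$ the set of continuous cocycles $G_{F_v}\to Y$ is finite. So the restriction of a cocycle $(x_N)$ along $G_{F_v}\to\Gamma_Q$ equals $x_N|_{G_{F_v}}$ for $\cF$-almost all $N$.

Given subspaces $L_v\subset H^1(F_v,V)$ for $v\in S$, let $\cT_{Q,L}$ be the space of classes $x\in H^1(\Gamma_Q,T)\otimes E$ such that $x|_{G_{F_v}}\in L_v$ for $v\in S$, and
\[ x(\tau_k)=\partial_k(x)\,e_k\quad\text{for some }\partial_k(x)\in E\qquad(k=1,\dots,r). \]
We write $\cT_{Q,f}$ when $L_v=H^1_f(F_v,V)$ for all $v$. Restricting $x$ to $G_F$ defines, as before, a derivation $d_x:\bbT^S\to E$. Put
\[ \chi_L(V)=\dim H^1_L(G_{F,S},V)-\dim H^1_{L^\perp}(G_{F,S},V(1)). \]
By the Greenberg--Wiles formula, $\chi_L(V)-\sum_v\dim L_v$ is independent of $L$. Since the Hodge--Tate weights are distinct, the same formula gives
\begin{equation}\label{eq_GW}
\chi_f(V)=1+[F^+:\bbQ]\big(n(n-1)-n^2\big)=-l_0,\qquad l_0:=n[F^+:\bbQ]-1.
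\end{equation}

\begin{proposition}\label{prop_PT}\leavevmode
\begin{enumerate}
\item The kernel of $\partial:\cT_{Q,L}\to E^r$ is $H^1_L(G_{F,S},V)$. If $Q$ is full, then $\dim\cT_{Q,L}=r+\chi_L(V)$.
\item Let $c\in\Sel(\rho)$. There is a list of at most $r_0$ marked elements, each with $\ord\delta\le b$, with the following property. For any Taylor--Wiles system $Q$ whose marked elements include these, there is $x\in\cT_{Q,f}$ with $\partial x\in\cO^r$ and $d_x\bmod\cO=\varpi^{a+b}d_c$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $m$, write $T_m=T/\varpi^m$, and let $N$ be large. At $v=v_{k,N}$, evaluation at the chosen element of inertia identifies $H^1(F_v,T_m)/H^1_{ur}$ with $T_m^{\sigma_k}$. The local pairing of $t\in T_m^{\sigma_k}$ with $\psi\in H^1(G_{F,S},W(1)[\varpi^m])$ is then $\tr(t\,\psi(\sigma_k))$, up to a sign that we may ignore.

(1) Let $L_{v,m}\subset H^1(F_v,T_m)$ be the image of the preimage of $L_v$ in $H^1(F_v,T)$. Poitou--Tate duality gives an exact sequence
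\[ 0\to H^1_{L_m}(G_{F,S},T_m)\to H^1_{L_m}(G_{F,S\cup Q_N},T_m)\to\bigoplus_kT_m^{\sigma_k}\to H^1_{L_m^\perp}(G_{F,S},W(1)[\varpi^m])^\vee. \]
Take the ultraproduct over $N$, using Lemma \ref{lem_internal}, then the inverse limit of these finite groups over $m$, and invert $p$. Restricting to $\bigoplus_kEe_k$, we obtain an exact sequence
\[ 0\to H^1_L(G_{F,S},V)\to\cT_{Q,L}\to E^r\to H^1_{L^\perp}(G_{F,S},V(1))^*. \]
If $Q$ is full, the last map is surjective.

(2) Let $C_!(Q_N,Y)$ be the mapping fibre of
\[ C^\bullet(G_{F,S\cup Q_N},Y)\to\textstyle\bigoplus_{v\in S}C^\bullet(G_{F_v},Y), \]
formed with normalized continuous cochains. We use global duality in the following form \cite[II.2--3]{Mil06}. The group $H^2(C_!(\emptyset,T_m))$ is dual to $H^1(G_{F,S},W(1)[\varpi^m])$. Restriction to inertia identifies $H^1(C_!(Q_N,T_m)/C_!(\emptyset,T_m))$ with $\bigoplus_{v\in Q_N}H^1(F_v,T_m)/H^1_{ur}$. The connecting map from the second group to the first is given by the local pairings.

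Represent $c$ by a cocycle, and lift it to a normalized continuous cochain $y:G_{F,S}\to V$. For $v\in S$, lift $c|_{G_{F_v}}$ to a cocycle $x_v$ whose class lies in $H^1_f(F_v,V)$. These all take values in $\varpi^{-s}T$, for some $s$. The pair $o=(dy,(y-x_v)_v)$ is a $2$-cocycle of $C_!(\emptyset,T)$, and so defines an element $[o]\in\mathcal X$. By Lemma \ref{lem_realize} we can write $\varpi^{a+b}[o]=\sum_kz_k\loc_{\sigma_k}$ with $z_k\in\cO$. This determines our list. We put $z_k=0$ for the other marked elements of $Q$.

For large $N$, the cocycle $\varpi^{a+b}o\bmod\varpi^m$ is then the differential of an element $(w,(w_v)_v)$ of $C^1_!(Q_N,T_m)$ such that $w$ takes the value $z_ku_k$ on the chosen element of inertia at $v_{k,N}$. Thus $\varpi^{a+b}y-w$ is a cocycle with values in $\varpi^{-s}T/\varpi^mT$. It lifts $\varpi^{a+b}c$, it takes the value $-z_ku_k$ on that element of inertia, and it is cohomologous to $\varpi^{a+b}x_v$ at each $v\in S$.

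For each $m$, the cocycles of $\Gamma_Q$ with these three properties therefore form a non-empty finite set. Any element $x$ of the inverse limit is as required, with $\partial_k(x)=-z_k\delta_k$.
\end{proof}

\section{Patching}

This section contains the main argument, from which the theorems of the introduction will follow in \S\ref{sec_deduction}. Let $F$ be a CM field, and let $\pi$ and $\rho$ be as in the introduction.

\begin{definition}\label{def_prepared}
We say that $(F,\pi,p)$ is \emph{prepared} if it satisfies hypotheses (1), (5) and (6) of \cite[Theorem 4.1]{AHTWa}, namely:
\begin{enumerate}
\item Every finite component of $\pi$ has an Iwahori-fixed vector.
\item The prime $p$, and each prime below a ramified place of $\pi$, splits in some imaginary quadratic subfield of $F$.
\item For each place $\overline v\mid p$ of $F^+$ there is another such place $\overline v'$, such that the local degrees at the remaining $p$-adic places of $F^+$ add up to more than $\frac12[F^+:\bbQ]$.
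\end{enumerate}
\end{definition}

\begin{theorem}\label{thm_main}
Suppose that $(F,\pi,p)$ is prepared and that $r_{\pi,\iota}|_{G_{F(\zeta_{p^\infty})}}$ is irreducible. Let $\Sigma$ be the set of finite places at which $\rho$ is not generic. Suppose that $\Sigma$ is empty, or else that the following condition holds:
\begin{enumerate}
\item[(I)] $\rho\otimes E\cong\rho_0\otimes\Ind_{F'}^F\chi$, where $\rho_0$ has dimension $n_0$, $F'/F$ is a cyclic CM extension of degree $m>n_0$, and $\chi$ is a de Rham character. Each $v\in\Sigma$ splits completely in $F'$, and the Weil--Deligne representation of $\chi$ is trivial at the places above $v$.
\end{enumerate}
Then:
\begin{enumerate}
\item[(a)] For every $c\in\Sel(\rho)$, the derivation $\varpi^{\kappa-3b}d_c$ factors through $\bbT$.
\item[(b)] $\length\varpi^\kappa\Sel(\rho)\le\length\cO/\eta\le\sum_i\length\cO/\eta_i<\infty$.
\end{enumerate}
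\end{theorem}

Preparedness is what allows us to quote Theorem \ref{thm_galois}. The condition on $\Sigma$ enters only in Proposition \ref{prop_tangent}.

\para\label{setup}
Let $S$ be a finite set of finite places, stable under complex conjugation, which contains the $p$-adic places and the ramified places of $\pi$. We require the residue characteristic of each place in $S$ to split in an imaginary quadratic subfield of $F$. We also require $S$ to contain a place $v_0\nmid2p$ at which $\pi$ is unramified, and whose residue characteristic is unramified in $F$. Then $\Sigma\subset S$, by \cite[Lemma 4.4]{AHTWa}.

Let $K'$ be the level subgroup of \cite[\S4.5]{AHTWa}. It is maximal outside $S$, Iwahori at $S-\{v_0\}$, and the principal congruence subgroup at $v_0$. Let $K=\prod_vK_v$ be any neat subgroup with $K'\le K\le\GL_n(\widehat\cO_F)$ and $(\pi^\infty)^K\ne0$.

Let $\mathfrak S_\bullet$ be the singular chain complex of $\GL_n(F)\backslash(X^G\times\GL_n(\bbA_F^\infty))$, where $X^G$ is the symmetric space and the second factor is discrete. Let $\cV$ be the lattice attached to the weight of $\pi$ in \emph{loc.\ cit.} For an open subgroup $U\le K$ we put $C(U)=\Hom_U(\mathfrak S_\bullet,\cV)$, and we set $C=C(K)$. The group $K$ acts freely on simplices. By the theory of Borel and Serre, $C$ is homotopy equivalent to a bounded complex of finite free $\cO$-modules; the same holds for $C(U)$ over $\cO[U'/U]$ when $U$ is normal in $U'\le K$. Put $q_1=[F^+:\bbQ]n(n+1)/2-1$.

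Fix a prime $\ell$ split in $F$ and prime to $S$. All our Taylor--Wiles places will be prime to $\ell$. As in \emph{loc.\ cit.}, we twist $\pi$ by an integral power of the norm, so that $\rho\oplus\rho^{c,\vee}\cyc^{1-2n}$ is generic above $\ell$. This does not change $\Sel(\rho)$, $a$ or $b$, and it changes $C$, $\lambda$ and $d_c$ only by an automorphism of $\bbT^S$.

\begin{proposition}\label{prop_cohomology}
As a Hecke module, $H^i(C)_\fq\otimes_{E,\iota}\bbC$ is a sum of $\binom{l_0}{q_1-i}$ copies of $(\pi^\infty)^K$. The complex $C$ satisfies the hypothesis of Lemma \ref{lem_eta}.
\end{proposition}

\begin{proof}
By \cite{FS98} and \cite{JS81}, only the cusp forms in $\pi$ contribute to $H^*(C)_\fq$. Their contribution is computed in \cite[Lemme 3.14]{Clo90}; see also \cite[Theorem 2.4.10]{ACC}.

Restriction to smooth simplices, and integration of differential forms, are Hecke-equivariant quasi-isomorphisms. They connect $C\otimes\bbC$ with the de Rham complex. The harmonic forms attached to $\pi$ form a subcomplex of the latter, killed by $\fq$ and with zero differentials, whose inclusion is a quasi-isomorphism after localization at $\fq$.
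\end{proof}

Fix morphisms $f:\cO[-q_1]\to C$ and $g:C\to\cO[-q_1]$ in $\bD(\bbT^S)$ such that $gf$ generates $\eta$. The space $H^{q_1}(C)_\fq$ is an absolutely simple module for the Hecke algebra at the places of $S$. So there is a Hecke operator $\mathsf e$ at $S$ which acts on it as a non-zero scalar $\lambda(\mathsf e)$ times an idempotent of rank one with the same kernel as $g$. After scaling, $\mathsf e$ preserves integral cochains at all the levels with component $K_S$ at $S$. On $H^i(C)_\fq$ it has rank $\binom{l_0}{q_1-i}$.

\para\label{para_local}
We next describe the level structure at a place $v\nmid p$. Fix $1\le n^+\le n$, and put $W^+=S_{n^+}\times S_{n-n^+}$. Let $\Delta_v=k(v)^\times(p)$. Let $J_v$ be the standard parahoric subgroup of type $(n^+,n-n^+)$, and let $J_{v,1}$ be the kernel of the map $J_v\to\Delta_v$ given by the determinant of the first block. It contains $\Iw_{v,1}=\ker(\Iw_v\to\Delta_v^n)$.

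The characters $t_{v,i}$ of \cite[Proposition 2.2.7]{ACC} make the group algebra $\cO[(\varpi_v^\bbZ\times\Delta_v)^n]$ act on $\Iw_{v,1}$-invariants. Let $\cA_v\subset\cB_v$ be the rings of invariants of $S_n$ and of $W^+$ in $\cO[(\varpi_v^\bbZ)^n]$. The ring $\cA_v$ is the spherical Hecke algebra. The ring $\cB_v$ classifies factorizations of $P_v(X)$ into two factors of degrees $n^+$ and $n-n^+$. It is finite free over $\cA_v$, and it is \'etale where the resultant $\Res_v\in\cB_v$ of the factors is invertible \cite[\S2]{Tho22}. The next lemma is adapted from \cite[\S3]{Tho22}.

\begin{lemma}\label{lem_hecke}
Let $Y$ be a smooth $\cO[\GL_n(F_v)]$-module.
\begin{enumerate}
\item The ring $\cO[(\varpi_v^\bbZ\times\Delta_v)^n]^{W^+}$ preserves $Y^{J_{v,1}}$.
\item If $(q_v-1)Y=0$, there are natural $\cB_v$-linear maps in both directions between $\cB_v\otimes_{\cA_v}Y^{\GL_n(\cO_{F_v})}$ and $Y^{J_v}$, and both composites equal $\Res_v$.
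\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is an identity in the Hecke algebra, so we may assume that $Y$ is an admissible complex representation. Let $Y'$ be its normalized Jacquet module for the Levi subgroup $M=\GL_{n^+}\times\GL_{n-n^+}$. The map $Y^{\Iw_{v,1}}\to(Y')^{\Iw_{v,1}\cap M}$ is an equivariant isomorphism, and by Jacquet's lemma it carries $Y^{J_{v,1}}$ onto $(Y')^{J_{v,1}\cap M}$. Each $\Delta_v$-eigenspace of the latter is the space of spherical vectors in a twist of $Y'$ by a character. The ring in question acts there through the centre of the Iwahori--Hecke algebra of $M$, so it preserves this space.

(2) By \cite[Proposition 2.2]{Tho22} and its proof, there is an element $\sum_iz_i\otimes w_i$ of $\cB_v\otimes_{\cA_v}\cB_v$ which annihilates the kernel of multiplication and satisfies
\[ \textstyle\sum_iz_iw_i=\Res_v,\qquad\sum_iz_i\,s(w_i)=0\quad(s\in S_n-W^+). \]
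Modulo $q_v-1$, the Iwahori--Hecke algebra is the group algebra of $\bbZ^n\rtimes S_n$, and the trace map $\operatorname{Tr}:Y^{J_v}\to Y^{\GL_n(\cO_{F_v})}$ is $\sum_{s\in S_n/W^+}s$. Define $\alpha(h\otimes y)=hy$ and $\beta(y)=\sum_iz_i\otimes\operatorname{Tr}(w_iy)$. In each composite the terms with $s\notin W^+$ vanish, and the remaining term is $\Res_v$.
\end{proof}

\para\label{para_patch}
Let $Q$ be a Taylor--Wiles system. At $v=v_{k,N}$ we take $n^+=\deg P^+_k$, and let $\varpi_v$ correspond to the chosen Frobenius lift. Let $C_N$ be the cochain complex at the level obtained from $K$ by putting $J_{v,1}$ at each $v\in Q_N$. It has commuting actions of $\mathsf e$, of $\Delta_N=\prod_{v\in Q_N}\Delta_v$, and of the ring
\[ \bbT_{Q,N}=\bbT^{S\cup Q_N}\otimes\bigotimes_{v\in Q_N}\cO[(\varpi_v^\bbZ\times\Delta_v)^n]^{W^+}. \]
This ring contains $\bbT^S=\bbT^{S\cup Q_N}\otimes\bigotimes_v\cA_v$.

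Let $\Lambda_Q=\cO\llbracket s_1,\dots,s_r\rrbracket$, $\hL_Q=E\llbracket s_1,\dots,s_r\rrbracket$ and $\fa=(s_1,\dots,s_r)$. We map $\Lambda_Q$ onto $\cO[\Delta_N]$ by sending $1+s_k$ to the image under $\Art^{-1}$ of the chosen element of inertia. Define
\[ D_Q=\varprojlim_m\ \prod\nolimits_\cF C_N/(\varpi,\fa)^m,\qquad\bT_Q=\Big(\prod_N\bbT_{Q,N}\Big)\otimes_\cO\Lambda_Q[\mathsf e]. \]
Then $D_Q$ is a complex of $\bT_Q$-modules. Each term of $C_N$ is the tensor product of $\cO[\Delta_N]$ with the corresponding term at level $\prod_vJ_v$. Consequently $D_Q^i\cong\oD_Q^i\llbracket s_1,\dots,s_r\rrbracket$, where $\oD_Q=D_Q/\fa$ is $\cO$-torsion-free.

For the empty system, the diagonal map $C\to D_\emptyset$ is $\bbT^S$-linear. It is a homotopy equivalence over $\cO$, since the construction is additive and does not change finite free modules. An element $(h_N)\in\prod_N\bbT^S$ acts on $H^*(C)$ as $\lim_\cF h_N$. We extend $\lambda$ to $\bT_\emptyset$ by $\lambda((h_N))=\lim_\cF\lambda(h_N)$.

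Now let $Q$ be a subsystem of a system $Q'$. The rings $\cA_v\subset\cB_v$ at $v=v_{k,N}$ do not depend on $N$. Let $\cA\subset\cB$ be their tensor products over the indices $k$ in $Q'-Q$, and let $\Res\in\cB$ be the product of the resultants. Lemma \ref{lem_hecke}(2) gives maps
\begin{equation}\label{eq_ab}
\cB\otimes_\cA D_Q\ \overset{\alpha}{\underset{\beta}{\rightleftarrows}}\ D_{Q'}\otimes_{\Lambda_{Q'}}\Lambda_Q,\qquad\alpha\beta=\Res,\quad\beta\alpha=\Res.
\end{equation}
They are linear for $\bT_{Q'}$, which acts on the left through the surjection $\bT_{Q'}\to\cB\otimes_\cA\bT_Q$ that makes the new diamond operators trivial.

Apply this to $\emptyset\subset Q$. The markings define a map $\cB\to\cO$ which agrees with $\lambda$ on $\cA$, hence a character $\lambda_Q:\bT_Q\to\cO$ with $\lambda_Q(\Res)=\delta_Q$. Let $\fQ$ be its kernel. For a $\hL_Q$-module $B$ of finite length, we put
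\[ \cH^i_Q(B)=H^i(D_Q\otimes_{\Lambda_Q}B)_\fQ. \]

\begin{proposition}\label{prop_patched}\leavevmode
\begin{enumerate}
\item $\cH^i_Q(E)$ is killed by $\fQ$ and has dimension $\binom{l_0}{q_1-i}$.
\item The image of $H^i(D_Q/\fa^j)$ in $\cH^i_Q(\hL_Q/\fa^j)$ is an $\cO$-lattice.
\item There is a quotient ring $M_Q=\hL_Q/I$, with $I$ generated by $l_0$ elements, and a homomorphism $\Theta:\bT_Q\to M_Q$ lifting $\lambda_Q$, such that $\cH^{q_1}_Q(B)\cong M_Q\otimes_{\hL_Q}B$ naturally and $\bT_Q$-linearly.
\item If $Q\subset Q'$, then $M_{Q'}\otimes_{\hL_{Q'}}\hL_Q=M_Q$ as $\bT_\emptyset$-algebras.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq_ab}, if $B$ is a $\hL_Q$-module then $\cH^i_{Q'}(B)$ is the localization of $\cB\otimes_\cA\cH^i_Q(B)$ at the kernel of $\lambda_{Q'}$. At that point $\cA\to\cB$ is \'etale, with trivial residue extension. So $\cH^i_{Q'}(B)=\cH^i_Q(B)$ whenever the latter is killed by a power of $\fQ$. Taking the smaller system to be empty, we deduce (1) from Proposition \ref{prop_cohomology}.

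The terms of $D_Q/\fa^j$ are flat over $\Lambda_Q/\fa^j$, so short exact sequences of modules $B$ give long exact sequences. Hence every $\cH^i_Q(B)$ is finite-dimensional and killed by a power of $\fQ$. Thus (4) will follow from (3).

(2) Finite-dimensionality implies that $H^i(D_Q/\fa^j)[1/p]$ surjects onto its localization, so the image spans. By \eqref{eq_ab} for $\emptyset\subset Q$, the $\cO$-module $\Res\cdot H^*(\oD_Q)$ is finite. Filtering by powers of $\fa$ shows that $\Res^j\cdot H^i(D_Q/\fa^j)$ is finite, as in \cite[Lemma 2.4]{AHTWa}. Since $\Res\notin\fQ$, the image is finite.

(3) The functor $\cH^{q_1}_Q$ is right exact, because $\cH^{q_1+1}_Q=0$. It is therefore given by tensor product with $M_Q=\varprojlim_j\cH^{q_1}_Q(\hL_Q/\fa^j)$. By (1) this module is cyclic, say $\hL_Q/I$, and the action of $\bT_Q$ defines $\Theta$. The long exact sequence gives a surjection
\[ \cH^{q_1-1}_Q(E)\to\ker\big(M_Q\otimes\fa/\fa^j\to M_Q/\fa^j\big)=(I+\fa^j)/(\fa I+\fa^j). \]
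For large $j$ the target is $I/\fa I$, by the Artin--Rees lemma. The source has dimension $l_0$.
\end{proof}

\para
We now bring in Galois representations. Let $C_N^{\Iw}$ be the cochain complex at the level obtained from $K'$ by putting $\Iw_{v,1}$ at each $v\in Q_N$. Let $\bbT_N^{\Iw}$ be the image of $\bbT_{Q,N}$ in $\End_{\bD(\cO[\Delta_N^n])}(C_N^{\Iw})$, localized at the maximal ideal $(\varpi,\fq)$ of $\bbT^S$.

\begin{theorem}\label{thm_galois}
There are an integer $N_1$, a bounded interval of Hodge--Tate weights, and an operator $\delta_\ell\in\bbT^S-\fq$ at $\ell$, with the following property. For each $N$ there is an ideal $I_N\le\bbT_N^{\Iw}$ with $I_N^{N_1}=0$, and a continuous determinant $\mathsf D_N$ of $G_{F,S\cup Q_N}$ over $\bbT_N^{\Iw}/I_N$, deforming that of $\overline\rho$, such that:
\begin{enumerate}
\item For $w\notin S\cup Q_N$, the characteristic polynomial of $\Frob_w$ is $P_w(X)$.
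\item For $v\in Q_N$, the restriction of $\mathsf D_N$ to $W_{F_v}$ is the determinant of $\bigoplus_it_{v,i}\circ\Art_{F_v}^{-1}$.
\item $\delta_\ell$ kills the image of the ideal of the pseudodeformation ring that defines the condition of being semistable with weights in the given interval \cite[\S3.2]{AHTWa}.
\end{enumerate}
\end{theorem}

\begin{proof}
This is \cite[Theorem 4.18]{AHTWa}, stated there for the dual chain complex, and deduced from \cite[Theorem 1.6]{Hev26} and \cite[Lemma 5.2.7, Proposition 5.2.8]{AHTWb}. In that paper the auxiliary places are chosen so that $\rho(\Frob_v)$ has distinct eigenvalues. The deduction makes no use of this choice.
\end{proof}

By \cite[Lemma 3.8]{Che14}, $\mathsf D_N$ factors through $\Gamma_N$.

\begin{proposition}\label{prop_rep}
Let $A$ be a quotient of $M_Q$ that is a domain. Then $\Theta$ induces a homomorphism $\prod_\cF\bbT_N^{\Iw}/I_N\to A$. The determinant over $A$ obtained from the $\mathsf D_N$ is that of a representation $\rho_A:\Gamma_Q\to\GL_n(A)$ lifting $\rho$. Moreover:
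\begin{enumerate}
\item For each Artinian quotient $B$ of $A$, the representation $\rho_B$ has bounded image. Its restriction to $G_{F_v}$ is continuous for $v\in S$, and semistable for $v\mid p$.
\item If $\rho_A(\phi_k)$ has non-zero discriminant, then $\rho_A(\tau_k)=1+s_k\tilde e_k$ for an idempotent $\tilde e_k\in M_n(A)$ lifting $e_k$.
\end{enumerate}
\end{proposition}

\begin{proof}
The complex $C_N^{\Iw}\otimes_{\cO[\Delta_N^n]}\cO[\Delta_N]$ is the cochain complex with level $\Iw_v\cap J_{v,1}$ at $v\in Q_N$, and it contains $C_N$. The trace is a $\Delta_N$-linear retraction up to the index $[K:K']\prod_v[J_v:\Iw_v]$. This index tends $p$-adically to a non-zero integer. So a sequence of operators that are null-homotopic on the $C_N^{\Iw}$ acts as zero on every $\cH^i_Q(B)$.

If $h_N$ vanishes in $\bbT_N^{\Iw}/I_N$, then $y_Nh_N^{N_1}$ is null-homotopic for some $y_N\in\bbT^S$ with $\lambda(y_N)\in\cO^\times$. Hence $\Theta((h_N))$ is nilpotent. This proves the first assertion.

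We obtain a determinant of the algebra $\mathcal E=\prod_\cF\cO\llbracket\Gamma_N\rrbracket$ over $A$. Approximating the components of an element of $\Gamma_Q$ by Frobenius elements, we see that its reduction to $E$ agrees on $\Gamma_Q$ with the determinant of $\rho$. This is absolutely irreducible, so by \cite[Theorem 2.22]{Che14} the determinant comes from a homomorphism $\rho_A:\mathcal E\to M_n(A)$, which we may take to lift $\rho$.

(1) By Proposition \ref{prop_patched}(2), the image of $\bT_Q$ in $B$ is finite over $\cO$. The entries of $\rho_B(y)$ are fixed linear combinations of finitely many traces $\tr\rho_B(y\gamma_i)$. So $R=\rho_B(\mathcal E)$ is a finite $\cO$-algebra.

The group $G_{F_v}$ is topologically finitely generated, so its subgroups of finite index are open \cite{NS07}. Thus $\rho_B|_{G_{F_v}}$ is continuous. So is $\bbZ_p\llbracket G_{F_v}\rrbracket\to R$, because for an open normal subgroup $U$ the kernel of $\bbZ_p\llbracket G_{F_v}\rrbracket\to\bbZ_p[G_{F_v}/U]$ is generated by finitely many elements $\gamma-1$ with $\gamma\in U$.

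Let $v\mid p$, and let $\mathcal I\le\bbZ_p\llbracket G_{F_v}\rrbracket$ be the common annihilator of the semistable representations with weights in our interval. It dies in any Cayley--Hamilton representation satisfying the semistability condition. So $\delta_\ell\tr\mathsf D_N(y\gamma)=0$ for $y\in\mathcal I$ and $\gamma\in\Gamma_N$. Since $\Theta(\delta_\ell)$ is a unit, $\rho_B(\mathcal I)=0$. By compactness, the annihilator of $R/p^m$ contains the annihilator of a single such semistable representation. So $R/p^m$ is a subquotient of a lattice in one. By Liu's theorem \cite{Liu07}, a representation all of whose torsion quotients have this property is semistable. Hence $R[1/p]$ is semistable, and so is $\rho_B|_{G_{F_v}}$.

(2) By the tame relation, for every $m$ the commutator of $\phi_k$ and $\tau_k$ is the $p^m$-th power of an element of $\prod_\cF\Gamma_N^+$. The image of this group under any $\rho_B$ has pro-$p$ closure. So $\rho_A(\phi_k)$ and $\rho_A(\tau_k)$ commute.

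The ring $\cB_v$ provides a factorization of the characteristic polynomial of $\rho_A(\phi_k)$ lifting $P_k^+P_k^-$. Let $\tilde e_k$ be the corresponding idempotent. Theorem \ref{thm_galois}(2) gives
\[ \tr\rho_A(\phi_k^i\tau_k)=\tr\big(\rho_A(\phi_k)^i(1+s_k\tilde e_k)\big)\qquad(i\ge0). \]
Over $\operatorname{Frac}A$, the commutant of $\rho_A(\phi_k)$ is spanned by its powers, and the trace form on it is non-degenerate. The assertion follows.
\end{proof}

The next proposition says that all the cocycles we need are automorphic.

\begin{proposition}\label{prop_tangent}
Any finite list of marked elements underlies a Taylor--Wiles system $Q$ with the following property. For each $x\in\cT_{Q,f}$ there is an $E$-algebra homomorphism $\xi:M_Q\to E[\eps]$ with
\[ \xi(s_k)=\partial_k(x)\eps,\qquad\xi\Theta(h)=\lambda(h)+\eps\,d_x(h)\quad(h\in\bbT^S). \]
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of places.} By Lemma \ref{lem_image} there is a marked element $\sigma$ with $\deg P^+=1$ such that $\rho(\sigma)$ has distinct eigenvalues. Let $Q^0$ be a system made from $l_0+1$ copies of it, and let $A_0$ be the quotient of $M_{Q^0}$ by a minimal prime. Then $\dim A_0\ge1$, so some $s_k$ is non-zero in $A_0$. By Proposition \ref{prop_rep}(2), $\rho_{A_0}(\tau_k)$ is conjugate to $\operatorname{diag}(1+s_k,1,\dots,1)$. So Lemma \ref{lem_coset} applies to $\rho_{A_0}(\Gamma_{Q^0})$ and the normal subgroup generated by this element.

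Using Lemma \ref{lem_realize}, extend the given list to one for which the $\loc_\sigma$ span $\mathcal X\otimes E$. For each $\sigma$ in the extended list, Lemma \ref{lem_coset} gives lifts $\gamma_N\in G_{F,S\cup Q_N^0}$ of $\sigma$ such that $\rho_{A_0}((\gamma_N))$ has non-zero discriminant. By the Chebotarev density theorem, choose places $v_N$ as in Definition \ref{def_TW}, such that $\Frob_{v_N}\to\sigma$ and such that the characteristic polynomials of $\Frob_{v_N}$ and $\gamma_N$ under $\mathsf D_N$ agree modulo $\varpi^N$. Then the element $(\operatorname{disc}P_{v_N})_N$ of $\bT_\emptyset$ is non-zero in $A_0$.

Together with $Q^0$, these places form a full system $Q'$, of size $r$ say. Let $Q\subset Q'$ be the subsystem corresponding to the given list. By Proposition \ref{prop_patched}(4), $A_0$ is a quotient of $M_{Q'}$. Let $A$ be the quotient of $M_{Q'}$ by a minimal prime contained in the kernel. Then $\dim A\ge r-l_0$, and every $\rho_A(\phi_k)$ has non-zero discriminant.

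\emph{Step 2: the generic case.} For $v\mid p$, let $H^1_{st}(F_v,V)$ be the space of semistable first-order deformations. For $v\nmid p$, let it be all of $H^1(F_v,V)$. If $v\notin\Sigma$, then $H^1_{st}=H^1_f$ \cite[Remark 1.2.9]{All16}.

Let $T_A\subset E^r$ be the tangent space of $A$. By Proposition \ref{prop_rep}, pushing $\rho_A$ forward defines a linear map $T_A\to\cT_{Q',st}$ whose composite with $\partial$ is the inclusion. We regard $T_A$ as a subspace of $\cT_{Q',st}$, and claim that
\begin{equation}\label{eq_claim}
\cT_{Q',f}\subset T_A.
\end{equation}
This implies the proposition. Indeed, a class $x\in\cT_{Q,f}\subset\cT_{Q',f}$ then comes from a map $M_{Q'}\to E[\eps]$ that kills $s_k$ for $k$ outside $Q$. This map factors through $M_Q$, by Proposition \ref{prop_patched}(4).

By Proposition \ref{prop_PT}(1) and \eqref{eq_GW}, we have $\dim\cT_{Q',f}=r-l_0\le\dim T_A$. If $\Sigma$ is empty, then $T_A\subset\cT_{Q',f}$, and \eqref{eq_claim} follows.

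\emph{Step 3: local components.} Suppose from now on that (I) holds. To prove \eqref{eq_claim} we may extend scalars to $\overline\bbQ_p$, complete, and replace $A$ by an irreducible component of the same dimension.

For $v\in\Sigma$, the Weil--Deligne representation of $\rho|_{G_{F_v}}$ is trivial on inertia. It defines a point $x_v=x_{0,v}^{\oplus m}$ of the scheme $\cZ_n$ of \S\ref{para_Z}, with $q=q_v$. Taking Weil--Deligne representations defines a map
\[ w_v:H^1_{st}(F_v,V)\to Z^1(x_v)/B^1(x_v). \]
This map is surjective, and $H^1_f(F_v,V)$ is the preimage of $Z^1_f(x_v)/B^1(x_v)$. For $v\nmid p$ this is Grothendieck's equivalence. For $v\mid p$, any first-order deformation of the $(\varphi,N)$-module can be given a lifted filtration; the result is weakly admissible, hence admissible \cite{CF00}. Moreover, a semistable extension class lies in $H^1_f$ exactly when the associated extension of modules with monodromy operator splits.

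Let $\cT_0\subset\cT_{Q',st}$ be the common kernel of the $w_v$. The kernel of $w_v$ has codimension $h^0(x_v)$ in $H^1_f(F_v,V)$. So Proposition \ref{prop_PT}(1) gives
\[ \dim\cT_0=r-l_0-\textstyle\sum_{v\in\Sigma}h^0(x_v). \]
Let $R_\Sigma$ be the completed local ring of $\prod_{v\in\Sigma}\cZ_n$ at $(x_v)_v$. Let $A^\square$ be the power series ring over $A$, in $|\Sigma|n^2$ variables, that parametrizes bases of the Weil--Deligne representations of the $\rho_A|_{G_{F_v}}$ lifting the given ones. There is a map $R_\Sigma\to A^\square$, whose relative tangent space has dimension
\[ d=\dim(T_A\cap\cT_0)+\textstyle\sum_vh^0(x_v)\le r-l_0. \]
Thus $A^\square$ is a quotient of $R_\Sigma\llbracket y_1,\dots,y_d\rrbracket$, which has dimension $|\Sigma|n^2+d$. But $A^\square$ is a domain of dimension at least $|\Sigma|n^2+r-l_0$. So $d=r-l_0$, which gives $\cT_0\subset T_A$, and $A^\square$ is a power series ring over an irreducible component $\prod_v\cC_v$ of $R_\Sigma$.

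It follows that $T_A=\cT_{Q',L}$, where $L_v=w_v^{-1}(T\cC_v/B^1(x_v))$ for $v\in\Sigma$, and $L_v=H^1_f(F_v,V)$ otherwise. Since $\partial$ is injective on $T_A$, we conclude that $H^1_L(G_{F,S},V)=0$.

\emph{Step 4: identifying $L$.} Write $V=V^d\oplus V^o$, where $V^d=\Ind_{F'}^F\ad\rho_0$ is the sum of the diagonal blocks and $V^o$ is the sum of the others. Applying \eqref{eq_GW} over $F'$ gives $\chi_f(V^d)=1-n_0m[F^+:\bbQ]=\chi_f(V)$. Hence $\chi_f(V^o)=0$.

Let $U_{1,v}$ be the space attached to $\cC_v$ by Lemma \ref{lem_local}. The conditions $L_v$ respect the decomposition of $V$, and
\[ 0=\dim H^1_L(G_{F,S},V^o)\ge\chi_L(V^o)=(m^2-m)\sum_{v\in\Sigma}(\dim U_{1,v}-n_0^2). \]
By Lemma \ref{lem_local} each term of the sum is non-negative, so each is zero. The same lemma now gives $L_v\supset H^1_f(F_v,V)$ for all $v$. This proves \eqref{eq_claim}.
\end{proof}

\para\label{para_arc}
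Let $Q$ be as in Proposition \ref{prop_tangent}, and let $x_1,\dots,x_j\in\cT_{Q,f}$ satisfy $\partial x_i\in\cO^r$. Substituting $s_k=\sum_i\partial_k(x_i)z_i$ in $D_Q$ gives a complex $D$ with terms $\oD_Q^\bullet\llbracket z_1,\dots,z_j\rrbracket$, on which $\bT_Q$ acts.

Let $B_i$ denote $E[\eps]$, with $z_{i'}$ acting as $\delta_{ii'}\eps$. By Propositions \ref{prop_patched}(3) and \ref{prop_tangent}, the module $\cH^{q_1}_Q(B_i)$ is free of rank one over $E[\eps]$, and $h\in\bbT^S$ acts on it as $\lambda(h)+\eps d_{x_i}(h)$. Below, $\alpha$, $\beta$ and $\Res$ refer to \eqref{eq_ab} for $\emptyset\subset Q$, and we put $D_\cB=\cB\otimes_\cA D_\emptyset$.

\begin{proof}[Proof of Theorem \ref{thm_main}]
(a) Let $c\in\Sel(\rho)$. Apply Proposition \ref{prop_tangent} to the list given by Proposition \ref{prop_PT}(2). We obtain $Q$ and $x$, with $\ord\delta_Q\le r_0b$ and $d_x\bmod\cO=\varpi^{a+b}d_c$. Let $h\in\ker(\bbT^S\to\bbT)$. Since $\kappa-3b=a+b+r_0b$, it suffices to show that $\delta_Qd_x(h)\in\cO$. Form $D$ as in \S\ref{para_arc}, with $j=1$.

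The complex $D_\cB$ is homotopy equivalent to a bounded complex of finite free $\cO$-modules. Choose $\theta_1\in\bT_Q$ acting on $H^*(D_\cB)\otimes E$ as a non-zero multiple of the projector onto the localization at $\fQ$. After scaling, $\theta_1$ is homotopic on $D_\cB$ to a map that factors through a complex with zero differentials and with free terms of ranks $\dim\cH^i_Q(E)$. These ranks are $1$ in degree $q_1$ and $0$ in degree $q_1+1$.

So Lemma \ref{lem_lift} applies to $D[q_1]$ and $\theta=\Res\cdot\theta_1$, whose reduction modulo $z$ is $\alpha\theta_1\beta$; here $y=\lambda_Q(\theta)\ne0$. It gives a complex $D'$ over $\cO\llbracket z'\rrbracket$, with $z=y^2z'$, and a class in $H=H^{q_1}(D')$ whose image in $\cH^{q_1}_Q(E)$ is non-zero.

The operator $h$ kills $H^{q_1}(C/\varpi^m)$ for all $m$. So it kills $H^{q_1}(C)$, and $\lambda(h)=0$. The operator $h'=\Res\cdot h$ acts on $\oD_Q$ as $\alpha h\beta$. It therefore kills the cohomology in degree $q_1$ of
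\[ D'/zD'=\oD_Q\times\textstyle\prod_{i\ge1}\oD_Q/y^2. \]
Consequently $h'H\subset zH$.

Now map $H$ to $\cH^{q_1}_Q(B_1)\cong E[\eps]$, on which $z$ acts as $\eps$ and $h'$ acts as $\delta_Qd_x(h)\eps$. Let $\overline H$ be the image of $H$ in $\cH^{q_1}_Q(E)\cong E$. We find that $\delta_Qd_x(h)\overline H\subset\overline H$. The $\cO$-module $\overline H$ is non-zero, and it is finitely generated by Proposition \ref{prop_patched}(2). Hence $\delta_Qd_x(h)\in\cO$.

(b) The second inequality and the finiteness follow from Lemma \ref{lem_eta} and Proposition \ref{prop_cohomology}. The group $\Sel(\rho)$ is the union of its finite submodules. So for the first inequality it suffices to show that if $c_1,\dots,c_j$ generate a submodule $\bigoplus_i\cO c_i\cong\bigoplus_i\cO/\varpi^{m_i}$, then
\begin{equation}\label{eq_goal}
\textstyle\sum_i(m_i-\kappa)\le\ord(gf).
\end{equation}
Apply Proposition \ref{prop_tangent} to the union of the lists attached to the $c_i$. We obtain $Q$ and $x_1,\dots,x_j$, with $\ord\delta_Q\le jr_0b$ and $d_{x_i}\bmod\cO=\varpi^{a+b}d_{c_i}$.

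By Lemma \ref{lem_trace}, the $d_{x_i}\bmod\cO$ generate a finite submodule of $\Hom_\cO(\fq,E/\cO)$ of length at least $\sum_i(m_i-a-4b)$. Choose $h_1,\dots,h_k\in\fq$ such that evaluation at the $h_l$ is injective on this submodule. By the theory of elementary divisors, the matrix $(d_{x_i}(h_l))$ has a minor $\mu$, possibly the empty one, with
\begin{equation}\label{eq_minor}
\textstyle-\ord\mu\ge\sum_i(m_i-a-4b).
\end{equation}

We apply Lemma \ref{lem_koszul} to $D[q_1]$, with $X_l$ acting as $h_l$. Choose a basis $(b_s)$ of $\cB$ over $\cA$, and define a $\bbT^S$-linear map $\mathrm{pr}:D_\cB\to D_\emptyset$ by $b_s\otimes y\mapsto\lambda_Q(b_s)y$. Identifying $D_\emptyset$ with $C$ in $\bD(\bbT^S)$, put
\[ \overline f=\alpha\circ(1\otimes f),\qquad\overline g=g\circ\mathrm{pr}\circ\beta. \]
On $H^{q_1}(D_\cB)$, the map $g\circ\mathrm{pr}$ is $\lambda_Q\otimes g$. By the choice of $\mathsf e$, it is $\lambda_Q$-equivariant. In particular $\overline g\,\overline f=\delta_Q\cdot gf$.

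It remains to check that $\overline g$ lifts. For each $B$, localization and truncation give a morphism $D_Q\otimes B\to\cH^{q_1}_Q(B)[-q_1]$, natural in $B$. For $B=E$, call it $\mathrm{can}$. By naturality, its composite with $D\to\oD_Q$ lifts to each $\cH^{q_1}_Q(B_i)[-q_1]$. So it is enough to see that $\overline g$, viewed as a morphism to $E[-q_1]$, is a multiple of $\mathrm{can}$.

Both factor through $\beta$, since $\beta$ is an isomorphism after localization at $\fQ$. The complex $(D_\cB)_\fq$ has no cohomology above degree $q_1$, so a morphism $D_\cB\to E[-q_1]$ in $\bD(\bbT^S)$ is determined by its effect on $H^{q_1}$. There, both maps factor through the one-dimensional space $\cH^{q_1}_Q(E)$, and $\mathrm{can}$ is non-zero. This is what we needed.

Lemma \ref{lem_koszul} now gives $\delta_Q\cdot gf\cdot\mu\in\cO$. With \eqref{eq_minor}, this yields
\[ \textstyle\sum_i(m_i-a-4b)\le\ord(gf)+jr_0b, \]
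which is \eqref{eq_goal}.
\end{proof}

\section{Deduction of the main theorems}\label{sec_deduction}

\begin{proof}[Proof of Theorem A]
Take $\kappa$ as in Definition \ref{def_marked}, and apply Theorem \ref{thm_main} with $\Sigma=\emptyset$. This gives (b). The $\cO$-linear derivations $\bbT\to E/\cO$ over $\lambda$ form the group $\Hom_\cO(\fq_\bbT/\fq_\bbT^2,E/\cO)$. For (a) we take the map $c\mapsto\varpi^{\kappa-3b}d_c$, whose kernel is killed by $\varpi^\kappa$ by Lemma \ref{lem_trace}.
\end{proof}

\begin{proof}[Proof of the Corollary]
We show that $a=b=0$. By hypothesis there is $\sigma\in G_F$ such that $\overline\rho(\sigma)$ is scalar and $\cyc(\sigma)\not\equiv1\bmod p$. Let $\sigma'$ be the prime-to-$p$ part of $\sigma$. Then $\rho(\sigma')$ is scalar and $\cyc(\sigma')\not\equiv1\bmod p$. So $a=0$.

By \cite[Theorem 9]{GHTT}, the semisimple elements of $\overline\rho(G_{F(\zeta_p)})$ span $M_n(\cO/\varpi)$. They have order prime to $p$, so they lie in $\overline\rho(G_{F(\zeta_{p^\infty})})$. By Hensel's lemma, their spectral projectors lift to the projectors of marked elements with $\delta\in\cO^\times$. These span $T$ by Nakayama's lemma, so $b=0$.
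\end{proof}

\begin{proof}[Proof of Theorem B]
Let $\mathcal P$ consist of $p$ and the primes below the ramified places of $\pi$. Fix an odd prime $m>n$. By the Grunwald--Wang theorem, choose an imaginary quadratic field $K_1$ in which every prime of $\mathcal P$ is inert, and a cyclic extension $M/\bbQ$ of degree $m$ in which every prime of $\mathcal P$ splits. We require each of these two fields to be ramified at a prime outside $\mathcal P$ that is unramified in $F$ and in the other field.

Put $F_1=FK_1$ and $F_1'=F_1M$. These are CM fields. The group $\operatorname{Gal}(F_1'/F)$ is cyclic of order $2m$, and is generated by inertia groups at places where $\rho\times\cyc$ is unramified. So $F_1'$ is linearly disjoint over $F$ from the field cut out by $\rho\times\cyc$.

Let $U$ be the norm one torus of $K_1M/M$. The group $U(M\otimes\mathbb R)\times\prod_{w\mid\mathcal P}U(M_w)$ is compact, and it embeds in $U(M)\backslash U(\bbA_M)$. So the latter group has a character $\psi$ that is trivial on each $U(M_w)$ with $w\mid\mathcal P$, and is $z\mapsto z^{k_i}$ at the $i$-th infinite place, for any prescribed integers $k_1,\dots,k_m$. We take the $k_i$ far apart. Then $\chi_\bbA(z)=\psi(z/z^c)$ is a unitary algebraic Hecke character of $K_1M$ with trivial components above $\mathcal P$. Let $\chi$ be the associated $p$-adic character.

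The representation $\Ind_{F_1'}^{F_1}(\rho\otimes\chi)$ is absolutely irreducible on $G_{F_1(\zeta_{p^\infty})}$. Otherwise, by Mackey's criterion, $\rho\otimes\chi$ and $\rho\otimes\chi^\sigma$ would be isomorphic on $G_{F_1'(\zeta_{p^\infty})}$ for some non-trivial $\sigma\in\operatorname{Gal}(F_1'/F_1)$. Then $(\chi/\chi^\sigma)^n$ would factor through the cyclotomic extension, so all its Hodge--Tate weights would be equal. But its weights at complex conjugate embeddings are non-zero and opposite.

By base change and automorphic induction \cite{AC89}, this representation is attached to the cuspidal representation
\[ \Pi_1=\mathrm{AI}_{F_1'/F_1}\big(\pi_{F_1'}\otimes(\chi_\bbA\circ\mathrm N_{F_1'/K_1M})\big)\otimes|\det|^{n(m-1)/2}. \]
It is regular algebraic, because $m$ is odd and the $k_i$ are far apart.

As in the proof of \cite[Theorem 5.1]{AHTWa}, using \cite[Lemma 5.1]{NT23}, we can find a soluble CM extension $F_2/F_1$ which does not change the image of $r_{\Pi_1,\iota}\times\cyc$, and such that the base change $\Pi$ of $\Pi_1$ is cuspidal and $(F_2,\Pi,p)$ is prepared. Put $F_2'=F_2M$. Then $\rho'=\Ind_{F_2'}^{F_2}(\rho\otimes\chi)$ is a model of $r_{\Pi,\iota}$.

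Let $v$ be a finite place of $F_2$ not lying above $\mathcal P$. Since $\chi_\bbA$ is unitary, the bound of Jacquet and Shalika \cite{JS81} for the Satake parameters of $\pi$ shows that every ratio of Frobenius eigenvalues of $\rho'$ at $v$ has complex absolute value less than $q_v$. So $\rho'$ is generic at $v$. The places above $\mathcal P$ split in $F_2'$, and the Weil--Deligne representation of $\chi$ is trivial there. Thus condition (I) holds. Theorem \ref{thm_main} and Lemma \ref{lem_trace} give conclusions (a) and (b) for $\rho'$.

Finally, $\Ind_{F_2'}^{F_2}\ad\rho$ is a direct summand of $\ad\rho'$. By Shapiro's lemma, $\Sel(\rho|_{G_{F_2'}})$ is a direct summand of $\Sel(\rho')$. The kernel of the restriction map $\Sel(\rho)\to\Sel(\rho|_{G_{F_2'}})$ is killed by $[F_2':F]$. So $\Sel(\rho)$ has finite exponent, and therefore $H^1_f(F,\ad r_{\pi,\iota})=0$.
\end{proof}

\end{document}
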